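# The minimal conductivity of the surface of a strong topological insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface of a disordered three-dimensional time-reversal invariant insulator with nontrivial $\mathbb Z_2$ index has Kubo conductivity at least $e^2/(\pi h)$. The constant is sharp. The bulk needs only a mobility gap, the surface disorder may be arbitrarily strong, and no independence or ergodicity is assumed. For stationary disorder it follows that surface states spread at least diffusively. The main tool is a sharp lower bound on the Dirichlet energy of an odd symmetric unitary with nontrivial $\mathbb Z_2$ index.

## 1. Introduction and results

### Previous work

Braverman and Haj Saeedi Sadegh [1] derive the bulk-edge correspondence of class AII from the $\mathbb Z_2$ index of odd symmetric Fredholm operators. Behind such correspondences lies a physical prediction: the boundary conducts whatever the disorder. A $\mathbb Z_2$ index is not a transport coefficient, so an equality of indices does not by itself prove this.

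For the one-dimensional edge of a planar system, much is known. The $\mathbb Z_2$ correspondence holds in a mobility gap [2]. A nontrivial index forces absolutely continuous edge spectrum, in a spectral gap for class AII [3] and in a mobility gap for the integer index [4].

For the two-dimensional surface of a strong topological insulator [5], metallic behaviour was predicted in 2007 from sigma models and numerics [6, 7]. The rigorous results I know are qualitative. Prodan and Schulz-Baldes [8] exclude boundary localization in the complex symmetry classes. Stoiber [9] proves, in all classes, that an interface between different strong phases cannot have a mobility gap. These results allow zero conductivity and subdiffusive motion.

We prove a positive lower bound on the conductivity, with the optimal constant. The constant $e^2/(\pi h)$ is familiar in physics as the conductivity of one Dirac cone at its apex [10].

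### Setting

Let $\mathcal H=\ell^2((\mathbb Z+\tfrac12)^3;\mathbb C^d)$. Let $\Theta$ be an on-site antiunitary with $\Theta^2=-1$. We write $A(x,y)$ for the $d\times d$ blocks of an operator, $1_x$ for the projection onto a site, and $\|\cdot\|_p$ for Schatten norms. Put $\langle x\rangle=1+|x|$, $\Lambda=1_{\{x_3>0\}}$ and $\Lambda_R=1_{\{0<x_3\le R\}}$.

Let $H$ on $\mathcal H$ and $\hat H$ on $\Lambda\mathcal H$ be random self-adjoint operators commuting with $\Theta$. We assume that their norms are bounded by a constant, that their blocks vanish for $|x-y|>r$, and that
$$\hat H(x,y)=H(x,y)\quad\text{if }x_3,y_3>0\text{ and }\max(x_3,y_3)>r .$$
Here $r$ is any constant. Nonrandom operators are allowed.

Set $G_z=(H-z)^{-1}$ and $\hat G_z=(\hat H-z)^{-1}$. Operators on $\Lambda\mathcal H$ are extended by zero. We make two assumptions at an energy $E$.

**(A1) Mobility gap.** For some $\kappa\in(0,1)$ and $C,c>0$,
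$$\mathbb E\|G_{E+i\xi}(x,y)\|^\kappa\le Ce^{-c|x-y|}\qquad\text{for all }x,y\text{ and all real }\xi\ne0 .$$
This is the Aizenman–Molchanov condition [11]. It holds in particular in a spectral gap.

Let $P=1_{(-\infty,E)}(H)$ and $n_j=x_j/|x|$. Put $\mathcal D=\sum_j n_j\gamma_j$ on $\mathcal H\otimes\mathbb C^2$, where $\gamma_j$ are the Pauli matrices. The strong $\mathbb Z_2$ index [12] is
$$\nu(P)=\dim\ker\big(P\mathcal DP|_{P\mathcal H\otimes\mathbb C^2}\big)\bmod2 .$$
Under (A1) it is almost surely defined, as we check in Section 4.

**(A2) Nontrivial index.** $\nu(P)=1$ almost surely.

Write $\zeta(x)=x_1+ix_2$. For a random operator $A$, define its horizontal second moment per unit area by
$$\mathsf m(A)=\liminf_{L\to\infty}\frac1{\pi L^2}\sum_{x:\,|\zeta(x)|\le L}\ \sum_y|\zeta(x-y)|^2\,\mathbb E\|A(x,y)\|_2^2 .$$
The **conductivity of the top $R$ layers**, in units of $e^2/h$, is
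$$\sigma_R(E,\eta)=\eta^2\,\mathsf m(\Lambda_R\hat G_{E+i\eta}).$$

Call $\hat H$ *stationary* if its law is invariant under horizontal translations. In that case $\sigma_R=\frac12(\sigma_{11}+\sigma_{22})$, where
$$\sigma_{jk}=2\eta^2\sum_x\sum_y(x_j-y_j)(x_k-y_k)\,\mathbb E\|\hat G_{E+i\eta}(x,y)\|_2^2$$
and $x$ runs over one vertical column of depth $R$. This is the usual Kubo–Greenwood formula [13], whose prefactor $(e^2/\hbar)\eta^2/\pi$ equals $2\eta^2e^2/h$. The dc limit is $\eta\downarrow0$.

Put $R_\eta=(\log\eta)^2$. By (A1), $\eta^2\mathbb E\|G_{E+i\eta}(x,y)\|^2\le C\eta^\kappa e^{-c|x-y|}$. Thus $R_\eta$ layers of the bulk have conductivity $O(R_\eta\eta^\kappa)$, which tends to zero.

### Results

**Theorem 1 (minimal conductivity).** *Assume (A1) and (A2).*

*(a) There are $C,\alpha>0$ such that*
$$\sigma_{R_\eta}(E,\eta)\ge\frac1\pi-C\eta^\alpha\qquad(0<\eta\le\tfrac12).$$

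*(b) Suppose that a fixed neighbourhood of $E$ almost surely misses the spectrum of $H$. Then there are $C,c>0$ such that, for every fixed $R\ge r$,*
$$\liminf_{\eta\downarrow0}\sigma_R(E,\eta)\ge\frac1\pi-Ce^{-cR}.$$

*(c) There is a nearest-neighbour model satisfying (A1) and (A2) for which $\sigma_{R_\eta}(E,\eta)\to1/\pi$.*

We prove (a) with $\zeta$ replaced throughout by any real-linear map $(x_1,x_2)\mapsto\zeta(x)\in\mathbb C$ of determinant one. Minimizing over $\zeta$ shows that, in the stationary case, every finite limit point of the tensor $(\sigma_{jk})$ with $R=R_\eta$ satisfies $\sqrt{\det\sigma}\ge1/\pi$.

**Theorem 2 (diffusion).** *Let $\hat H$ be stationary, and let (A1) and (A2) hold for almost every $E$ in an open set $I$. For real $\chi\in C_c^\infty(I)$ put*
$$M_\chi(T)=\frac2T\int_0^\infty e^{-2t/T}\,\mathsf m\big(\Lambda_{(\log T)^2}\,e^{-it\hat H}\chi(\hat H)\big)\,dt .$$
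*Then*
$$\liminf_{T\to\infty}\frac{M_\chi(T)}T\ge\frac1{\pi^2}\int\chi(E)^2\,dE .$$

By time-reversal symmetry, $M_\chi(T)$ is the time-averaged horizontal mean square displacement of the states $\chi(\hat H)\delta_{x,a}$, summed over the orbitals $a$ and the sites $x$ of one column of depth $(\log T)^2$.

For generic disorder the conductivity is expected to diverge logarithmically [7]. We do not prove this, and we make no claim about spectral type.

### Outline

The conductivity is one quarter of the Dirichlet energy of the Cayley transform $1+2i\eta\hat G$. Section 2 defines an index for unitaries supported near the surface and relates it to $\nu(P)$. Section 3 shows that a nontrivial index costs energy at least $4/\pi$. Section 4 uses the mobility gap to cut off the Cayley transform in the bulk, at a cost that vanishes as $\eta\downarrow0$.

## 2. The surface index

An operator is *odd symmetric* if $\Theta A^*\Theta^{-1}=A$. Examples are scalar multiplication operators and complex functions of self-adjoint operators commuting with $\Theta$. If $A$ and $B$ are odd symmetric, so are $AB+BA$ and $ABA$, and $\|A(x,y)\|=\|A(y,x)\|$.

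We use the following theorem [14]: on odd symmetric Fredholm operators,
$$\operatorname{ind}_\tau A=\dim\ker A\bmod2$$
is locally constant in norm. In particular, odd symmetric compact perturbations do not change it.

Let $\mathcal K$ be the compact operators. Let $\mathcal C$ be the $C^*$-algebra of operators $A$ with $[n_j,A]\in\mathcal K$ for $j=1,2,3$. It contains all bounded finite-range operators. Modulo $\mathcal K$, its elements commute with every continuous function of $n=(n_1,n_2,n_3)$.

Put $\ell=(n_1^2+n_2^2)^{1/2}$. The norm closure $\mathcal I$ of $\ell\,\mathcal C+\mathcal K$ is a two-sided ideal in $\mathcal C$. It contains every bounded scalar function of $x$ that tends to zero as $\ell(x)\to0$. In particular it contains $\Lambda_R$ and $\Lambda-\vartheta$, where
$$\vartheta=\pi^{-1}\arccos(-n_3).$$
Hence $\Lambda$ is central in $\mathcal C/\mathcal I$.

Let $u=\zeta/|\zeta|$. Since $u\ell$ is a continuous function of $n$,
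$$[u,A]\in\mathcal K\qquad\text{for all }A\in\mathcal I. \tag{1}$$

A **surface unitary** is an odd symmetric unitary $V$ with $V-1\in\mathcal I$. By (1), $Vu+uV$ is a compact perturbation of $2Vu$. We can therefore define
$$\operatorname{Ind}V=\operatorname{ind}_\tau(Vu+uV).$$
This index is constant on norm-continuous paths of surface unitaries. It does not depend on $\zeta$, because $SL_2(\mathbb R)$ is connected.

**Proposition 3.** *If $P\in\mathcal C$ is a projection commuting with $\Theta$, then $e^{2\pi i\Lambda P\Lambda}$ is a surface unitary with index $\nu(P)$.*

The exponential is the usual boundary map of K-theory [8]. The operator $\mathcal L$ in the proof is modelled on the superconducting vortex of Fu and Kane [15].

*Proof.* Modulo $\mathcal I$, the operator $\Lambda P\Lambda$ is a projection. So its exponential is a surface unitary.

Take $\zeta=x_1+ix_2$. For $0\le Y\le1$ commuting with $\Theta$, set
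$$\mathsf c=\cos\pi Y,\quad\mathsf s=\sin\pi Y,\quad a=\mathsf s^{1/2},\quad
\mathbf u=\begin{pmatrix}0&u^*\\u&0\end{pmatrix},\quad
\mathcal L(Y)=-\gamma_3\mathsf c+a\mathbf ua .$$

*Step 1: $\ker\mathcal L(Y)\cong\ker(Vu+uV)$ for $V=e^{2\pi iY}$.*

Put $b=-\gamma_3\mathsf c$ and $\mathcal M=b+\mathbf ua^2$. Then $ab=ba$, $b^2+a^4=1$ and $\mathcal La=a\mathcal M$. So $a$ maps $\ker\mathcal M$ into $\ker\mathcal L$.

This map is injective, since $a\xi=\mathcal M\xi=0$ gives $b\xi=0$ and hence $\xi=0$. It is also onto. If $\mathcal L\psi=0$, then $\xi=a^3\psi-b\mathbf ua\psi$ satisfies $a\xi=\psi$ and $b\xi=-\mathbf ua\psi$, so $\mathcal M\xi=0$.

The equation $\mathcal M(\xi_1,\xi_2)=0$ reads $(u\mathsf c\xi_1,u\mathsf s\xi_1)=(\mathsf s\xi_2,-\mathsf c\xi_2)$. Applying the unitary $\left(\begin{smallmatrix}\mathsf c&\mathsf s\\\mathsf s&-\mathsf c\end{smallmatrix}\right)$ turns it into
$$(\mathsf cu\mathsf c+\mathsf su\mathsf s)\xi_1=0,\qquad\xi_2=(\mathsf su\mathsf c-\mathsf cu\mathsf s)\xi_1 .$$
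Step 1 now follows from the identity
$$Vu+uV=2e^{i\pi Y}(\mathsf cu\mathsf c+\mathsf su\mathsf s)e^{i\pi Y}.$$

*Step 2: deformation.*

The operator $\mathcal L(Y)$ is self-adjoint and anticommutes with the antiunitary $J(\psi_1,\psi_2)=(-\Theta\psi_2,\Theta\psi_1)$. For self-adjoint Fredholm operators with this symmetry, the nonzero eigenvalues near zero come in pairs $\pm\lambda$. So the parity of the kernel dimension is locally constant.

Let $Y_t=(1-t)\Lambda P\Lambda+tP\vartheta P$ for $0\le t\le1$. Modulo $\mathcal I$, this is the projection $\Lambda P$. Hence $a\in\mathcal I$. From (1) and $\gamma_3\mathbf u=-\mathbf u\gamma_3$ we get $\mathcal L(Y_t)^2=1$ modulo $\mathcal K$. So $\mathcal L(Y_t)$ is a continuous Fredholm path.

At $t=1$ we have, modulo $\mathcal K$,
$$\mathsf c=-n_3P+1-P,\qquad\mathsf s=\ell P,\qquad\mathcal L(Y_1)=P\mathcal DP-(1-P)\gamma_3 .$$
The operator $P\mathcal DP-(1-P)\gamma_3$ is self-adjoint and anticommutes with $J$, and its kernel has parity $\nu(P)$. So $\ker\mathcal L(Y_0)$ has parity $\nu(P)$. Apply Step 1. ∎

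## 3. A sharp energy inequality

**Theorem 4.** *Let $V$ be a random surface unitary with $\operatorname{Ind}V=1$ almost surely. Suppose that, for every $m$,*
$$\mathbb E\|(V-1)(x,y)\|_2^2\le C_m(1+|x-y|+|x_3|)^{-m}. \tag{2}$$
*Then $\mathsf m(V)\ge4/\pi$.*

For periodic two-dimensional band projections, a sharp $\mathbb Z_2$ bound on the quantum metric was obtained by Yu, Herzog-Arbeitman and Bernevig using Wilson loops [16]. Here there is no Brillouin zone. We use instead an area inequality for self-commutators, in the tradition of Berger–Shaw and Voiculescu [17], and prove the version we need.

**Lemma 5.** *Let $u$ be unitary and $S-Lu$ compact, with $L>0$. Suppose that every $\lambda$ with $|\lambda|<L$ is an eigenvalue of $S$. If $K\ge0$ and $SS^*-S^*S\le K$, then $\operatorname{Tr}K\ge L^2$.*

*Proof.* Fix $0<L'<L$. Write $S=S_0+F$, where $F$ has finite rank and $\|S_0-Lu\|<L-L'$. For $|\lambda|<L'$, consider the holomorphic matrix
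$$M(\lambda)=1+F(S_0-\lambda)^{-1}\quad\text{on }\operatorname{ran}F .$$
The operator $(S_0-\lambda)^{-1}$ maps $\ker M(\lambda)$ bijectively onto $\ker(S-\lambda)$. Thus $\det M\equiv0$.

Take a nonzero solution of $M\xi=0$ over the field of fractions of the holomorphic functions on this disc. Clear denominators and divide by a power of $\lambda$, so that $\xi$ is holomorphic and $\xi(0)\ne0$. Then
$$v(\lambda)=(S_0-\lambda)^{-1}\xi(\lambda)=\sum_{k\ge0}v_k\lambda^k$$
converges for $|\lambda|<L'$. Its coefficients satisfy $v_0\ne0$, $Sv_0=0$ and $Sv_k=v_{k-1}$. In particular they are linearly independent.

Let $Q_k$ be the projection onto the span of $v_0,\dots,v_{k-1}$. Put $h_k=\|(1-Q_k)v_k\|$ and $e_k=(1-Q_k)v_k/h_k$. For $k\ge1$, the operator $S$ maps $\operatorname{ran}Q_k$ into $\operatorname{ran}Q_{k-1}$. Therefore $\langle e_{k-1},Se_k\rangle=h_{k-1}/h_k$, and
$$\operatorname{Tr}K\ge\operatorname{Tr}Q_k(SS^*-S^*S)Q_k=\|Q_kS(1-Q_k)\|_2^2\ge(h_{k-1}/h_k)^2 .$$
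So $\|v_k\|\ge h_k\ge h_0(\operatorname{Tr}K)^{-k/2}$. The radius of convergence of $v$ is then at most $(\operatorname{Tr}K)^{1/2}$. Let $L'\uparrow L$. ∎

*Proof of Theorem 4.* For $L\ge1$, let $\Gamma=\{x:|\zeta(x)|\le L,\ |x_3|\le L\}$. Let $N$ be multiplication by
$$N_x=\begin{cases}\zeta(x),&x\in\Gamma,\\Lu(x),&x\notin\Gamma,\end{cases}$$
and set $S=\frac12(N+V^*NV)$.

*Step 1: a disc of eigenvalues.*

The operator $N-Lu$ has finite rank, so $S-Lu$ is compact by (1). For $|\lambda|<L$, the operator
$$2V(S-\lambda)=V(N-\lambda)+(N-\lambda)V$$
is therefore Fredholm, and it is odd symmetric. At $\lambda=0$ it is a finite-rank perturbation of $L(Vu+uV)$. Its $\tau$-index is thus $1$ throughout the disc. So $S$ almost surely satisfies the hypotheses of Lemma 5.

*Step 2: the self-commutator.*

Let $A=\frac12V^*[N,V]$, so that $A^*=\frac12V^*[N^*,V]$. Both $S-A=N$ and $S+A=V^*NV$ are normal. Adding their self-commutators gives $SS^*-S^*S=A^*A-AA^*$. Hence, with strong convergence,
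$$4(SS^*-S^*S)=\sum_wB_w,\qquad B_w=[N,V]^*1_w[N,V]-[N^*,V]^*1_w[N^*,V].$$
The blocks of $B_w$ are
$$B_w(x,y)=2i\,\omega(w,x,y)\,V(w,x)^*V(w,y),$$
where
$$\omega(w,x,y)=\operatorname{Im}\big(\overline{(N_w-N_x)}\,(N_w-N_y)\big).$$
Note that $|\omega|$ is twice the area of the triangle with vertices $N_w,N_x,N_y$.

Apply Lemma 5 with
$$4K=\sum_{|\zeta(w)|\le L}[N,V]^*1_w[N,V]+\sum_{|\zeta(w)|>L}|B_w| .$$
The estimates below show that $K$ is almost surely trace class. Taking expectations,
$$4L^2\le\sum_{|\zeta(w)|\le L}\sum_x|N_w-N_x|^2\,\mathbb E\|V(w,x)\|_2^2+\sum_{|\zeta(w)|>L}\mathbb E\|B_w\|_1. \tag{3}$$

*Step 3: the inner sum.*

On the slab $|x_3|\le L$, the point $N_x$ is the nearest point to $\zeta(x)$ in the closed disc of radius $L$. So $|N_w-N_x|\le|\zeta(w-x)|$ when both sites lie in the slab.

For all other pairs, $|w-x|+|w_3|>L$ and $|N_w-N_x|\le2L$. By (2), these pairs contribute $O(1)$ to the first sum in (3).

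*Step 4: the outer sum is $O(L)$.*

Put $t=|\zeta(w)|>L$ and $\delta=1+|w-x|+|w-y|+|w_3|$.

If $x,y\notin\Gamma$, the triangle is inscribed in a circle of radius $L$. Its area is the product of its sides divided by $4L$. Each side is at most $CL\delta/t$, because $\big|z/|z|-z'/|z'|\big|\le2|z-z'|/|z|$. Thus $|\omega|\le CL^2\delta^3t^{-3}$.

If $x$ or $y$ lies in $\Gamma$, then $t-L\le C\delta$. The bounds in Step 3 give $|N_w-N_x|,|N_w-N_y|\le C\delta$. Thus $|\omega|\le C\delta^2\le C\delta^5(1+t-L)^{-3}$.

If $x=w$ or $y=w$, then $\omega=0$. Otherwise (2) and Cauchy–Schwarz give
$$\mathbb E\big[\|V(w,x)\|_2\|V(w,y)\|_2\big]\le C_m\delta^{-m}.$$
Bound $\|B_w\|_1$ by the sum of the trace norms of its blocks, and sum over $x$, $y$ and $w_3$. The outer sum in (3) is then at most
$$C\sum_{(w_1,w_2):\,t>L}\big(L^2t^{-3}+(1+t-L)^{-3}\big)=O(L).$$

Combining these estimates,
$$4L^2\le\sum_{|\zeta(w)|\le L}\sum_x|\zeta(w-x)|^2\,\mathbb E\|V(w,x)\|_2^2+O(L).$$
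Divide by $\pi L^2$ and let $L\to\infty$. ∎

## 4. Proof of Theorem 1(a)

In this section $0<\eta\le\frac12$ and $R=R_\eta$. Put $\rho=1_{\{x_3>R\}}$ and $\rho'=1-\rho$. Write $G$ and $\hat G$ for the resolvents at $E+i\eta$. Constants are independent of $\eta$.

Let $g(t)=\pi^{-1}\arg(t-E+i\eta)\in(0,1)$, and put $\phi=g(H)-P$. The Cayley transforms are the following unitaries on $\mathcal H$:
$$U=1+2i\eta G=e^{2\pi ig(H)}=e^{2\pi i\phi},\qquad\hat U=1+2i\eta\hat G=e^{2\pi ig(\hat H)} .$$
Recall that $g(\hat H)$ is extended by zero. We shall apply Theorem 4 to
$$V=W\hat UW,\qquad W=e^{-i\pi\rho\phi\rho}.$$

### 4.1 The index of $V$

By (A1) and $\|G_{E+i\xi}\|\le|\xi|^{-1}$,
$$\mathbb E\|G_{E+i\xi}(x,y)\|\le C|\xi|^{\kappa-1}e^{-c|x-y|}. \tag{4}$$
As $\xi\to0$, the operator $\xi G_{E+i\xi}$ converges strongly to $i1_{\{E\}}(H)$. By Fatou's lemma, $E$ is almost surely not an eigenvalue of $H$. Consequently
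$$\phi=\frac1\pi\arctan\frac\eta{H-E}=\frac1{2\pi}\int_0^\eta(G_{E+i\xi}+G_{E-i\xi})\,d\xi$$
in the weak sense. Therefore
$$\|\phi\|\le\tfrac12,\qquad\mathbb E\|\phi(x,y)\|\le C\eta^\kappa e^{-c|x-y|}. \tag{5}$$

Split $[n_j,\phi]$ into diagonals, as in [13], and use $|n_j(x+b)-n_j(x)|\le2|b|/|x|$. By (5) and Jensen's inequality,
$$\mathbb E\|[n_j,\phi]\|_4\le C\sum_{b\in\mathbb Z^3}\Big(\sum_x|b|^4|x|^{-4}e^{-c|b|}\Big)^{1/4}<\infty .$$
So $\phi\in\mathcal C$ almost surely. Since $g(H)\in\mathcal C$, also $P\in\mathcal C$, and $\nu(P)$ is defined.

For $0\le t\le1$, consider the odd symmetric unitaries
$$V_t=e^{-i\pi t\rho\phi\rho}\,\exp\!\big(2\pi i[(1-t)\Lambda P\Lambda+t\,g(\hat H)]\big)\,e^{-i\pi t\rho\phi\rho}.$$
In $\mathcal C/\mathcal I$ the projection $\rho=\Lambda$ is central and $\hat H=\Lambda H$. Hence $g(\hat H)=\Lambda(P+\phi)$ in this quotient. Since $P$ and $\phi$ commute, the image of $V_t$ is $e^{2\pi i\Lambda P}=1$.

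Thus $V_t$ is a path of surface unitaries from $e^{2\pi i\Lambda P\Lambda}$ to $V$. Proposition 3 gives a bulk-surface correspondence in the mobility gap:
$$\operatorname{Ind}V=\nu(P)\quad\text{almost surely}. \tag{6}$$

### 4.2 The cost of the cutoff

Consider families of random operators indexed by $\eta$, with norms bounded by a constant. Call such a family *local* if, for every $m$,
$$\mathbb E\|A(x,y)\|\le C_m\langle x-y\rangle^{-m}.$$
Call it *negligible* if, for some $\alpha>0$ and every $m$,
$$\mathbb E\|A(x,y)\|\le C_m\,\eta^\alpha\langle x-y\rangle^{-m}\langle x_3-R\rangle^{-m}.$$

**Lemma 6.**

*(i) Products of local families are local. The product of a local and a negligible family, in either order, is negligible.*

*(ii) If $A$ is local and self-adjoint with $\|A\|\le1$, then $e^{itA}$ is local, uniformly for $|t|\le2\pi$.*

*Proof.* (i) Boundedness and Cauchy–Schwarz give
$$\mathbb E\|(AB)(x,y)\|\le C\sum_w\big(\mathbb E\|A(x,w)\|\;\mathbb E\|B(w,y)\|\big)^{1/2}.$$
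Now use $\langle x-y\rangle\le\langle x-w\rangle\langle w-y\rangle$ and $\langle x_3-R\rangle\le\langle x-w\rangle\langle w_3-R\rangle$.

(ii) Let $s=|x-y|\ge1$ and $k\ge1$. For $0\le j\le k$, let $p_j$ be the projection onto the closed ball of radius $js/(k+1)$ about $y$. Then
$$\|(1-p_j)A^jp_0\|\le\|(1-p_j)Ap_{j-1}\|+\|(1-p_{j-1})A^{j-1}p_0\| .$$
Since $p_0=1_y$ and $1_xp_k=0$, it follows that
$$\mathbb E\|A^k(x,y)\|\le\sum_{j=1}^k\mathbb E\|(1-p_j)Ap_{j-1}\|\le C_m\,k\,s^3\Big(\frac{k+1}s\Big)^m .$$
Multiply by $|t|^k/k!$ and sum over $k$. ∎

**Lemma 7.** *The family $\mathcal E=V-1-2i\eta\Lambda_R\hat G$ is negligible.*

*Proof.* Let $\phi_0=\rho\phi\rho+\rho'\phi\rho'$ and $U_0=e^{2\pi i\phi_0}$. The block $(\phi-\phi_0)(x,y)$ vanishes unless $|x_3-R|\le|x-y|$. So $\phi-\phi_0$ is negligible by (5). By Lemma 6, so is
$$U-U_0=2\pi i\int_0^1e^{2\pi it\phi}(\phi-\phi_0)e^{2\pi i(1-t)\phi_0}\,dt .$$

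Next let $B=H\Lambda-\hat H$. Its blocks $B(x,y)$ vanish unless $|x_3|\le r$ and $0<y_3\le r$. The resolvent identity is
$$\hat G=G\Lambda+GB\hat G. \tag{7}$$
Hence $\Delta=\hat U-U$ satisfies
$$\Delta=G\,1_{\{x_3\le r\}}\cdot2i\eta(B\hat G-1+\Lambda).$$
The last factor is uniformly bounded. By (4),
$$\mathbb E\|\Delta(x,y)\|\le C\eta^{-1}e^{-cx_3}\qquad(x_3>0).$$

The Combes–Thomas estimate [18, Theorem 10.5] gives
$$\|G(x,y)\|+\|\hat G(x,y)\|\le C\eta^{-1}e^{-c\eta|x-y|}. \tag{8}$$
So also $\|\Delta(x,y)\|\le Ce^{-c\eta|x-y|}$. For $x_3>R$, the geometric mean of the two bounds on $\Delta$ yields
$$\mathbb E\|\Delta(x,y)\|\le C_m\,\eta^{-m-1/2}e^{-cR/2}\langle x-y\rangle^{-m}\langle x_3-R\rangle^{-m}.$$
Since $R=(\log\eta)^2$, the factor $e^{-cR/2}$ decays faster than every power of $\eta$. So $\rho\Delta$ is negligible. By odd symmetry of $\Delta$, so is $\Delta\rho$.

Put $D=\hat U-U_0$. We have shown that $\rho D$ and $D\rho$ are negligible. Moreover $W=\rho'+\rho W\rho$ is local, and $WU_0W=\rho+\rho'U_0$. Modulo negligible families,
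$$V=WU_0W+WDW\equiv\rho+\rho'U_0+\rho'D=\rho+\rho'\hat U=1+2i\eta\Lambda_R\hat G .\qquad∎$$

For each fixed $\eta$, Lemma 7 and (8) show that $V$ satisfies (2). By (6) and (A2), Theorem 4 applies.

Lemma 7 also shows that $\sum_{x,y}|\zeta(x-y)|^2\mathbb E\|\mathcal E(x,y)\|_2^2\le C\eta^\alpha$ when $x$ runs over any one vertical column. Minkowski's inequality now gives
$$\frac2{\sqrt\pi}\le\mathsf m(V)^{1/2}\le2\,\sigma_{R_\eta}(E,\eta)^{1/2}+C\eta^{\alpha/2}.$$
After renaming $\alpha$, this is Theorem 1(a). ∎

## 5. Fixed depth and diffusion

### Proof of Theorem 1(b)

In a spectral gap, the Combes–Thomas estimate gives $\|G(x,y)\|\le Ce^{-c|x-y|}$, uniformly in $\eta$ and in the disorder. Define $F\ge0$ by
$$F(x)^2=\eta^2\sum_y|\zeta(x-y)|^2\,\mathbb E\|\hat G(x,y)\|_2^2 .$$
From (7), Minkowski's inequality and $\eta\|1_w\hat G\|_2\le\sqrt d$, we get
$$F(x)\le C\eta+C\sum_{w:\,0<w_3\le r}e^{-c|x-w|}\big(F(w)+1\big).$$

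Square this using Cauchy–Schwarz, and sum over $R<x_3\le R_\eta$ and $|\zeta(x)|\le L$. For fixed $\eta$, the function $F$ is bounded by (8). So the sites $w$ with $|\zeta(w)|>L$ contribute $O(L)$. For $r\le R\le R_\eta$ we obtain
$$\sigma_{R_\eta}\le\sigma_R+Ce^{-cR}(\sigma_R+1)+C\eta^2R_\eta .$$
Let $\eta\downarrow0$ and apply part (a). ∎

### Proof of Theorem 2

Put $\eta=1/T$ and $R=R_\eta$. By stationarity, when $A$ is a function of $\hat H$,
$$\mathsf m(\Lambda_RA)=\sum_x\mathbb E\|1_x[\zeta,A]\|_2^2,$$
where $x$ runs over one column of depth $R$. Plancherel's theorem in the time variable gives
$$\frac{M_\chi(T)}T=\frac1\pi\int_{\mathbb R}\eta^2\,\mathsf m\big(\Lambda_R\hat G_{E+i\eta}\,\chi(\hat H)\big)\,dE. \tag{9}$$

Fix $E$ and let $q(t)=(\chi(t)-\chi(E))/(t-E)$, a smooth function. The commutator $[\zeta,q(\hat H)]$ is bounded by a constant. Indeed, one can cut off $q$ outside a fixed interval containing the spectrum, represent it by its Fourier transform, and use $\|[\zeta,e^{is\hat H}]\|\le C|s|$.

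We have $\hat G\chi(\hat H)=\chi(E)\hat G+(1+i\eta\hat G)q(\hat H)$. Therefore
$$[\zeta,\hat G\chi(\hat H)]=[\zeta,\hat G]\big(\chi(E)+i\eta q(\hat H)\big)+(1+i\eta\hat G)[\zeta,q(\hat H)].$$
It follows that
$$\eta\,\mathsf m\big(\Lambda_R\hat G\chi(\hat H)\big)^{1/2}\ge\big(|\chi(E)|-C\eta\big)\,\sigma_R(E,\eta)^{1/2}-C\eta R^{1/2}.$$
By Theorem 1(a), the integrand in (9) has lower limit at least $\chi(E)^2/\pi$ for almost every $E$. Fatou's lemma completes the proof. ∎

## 6. Sharpness: proof of Theorem 1(c)

Take $d=4$, $\Gamma_j=\gamma_1\otimes\gamma_j$ and $\Gamma_0=\gamma_3\otimes1$. Let $\Theta$ be $1\otimes i\gamma_2$ composed with complex conjugation. Consider the Wilson–Dirac model
$$H(k)=\sum_{j=1}^3\sin k_j\,\Gamma_j+\mu(k)\Gamma_0,\qquad\mu(k)=2-\sum_{j=1}^3\cos k_j,$$
with $\hat H=\Lambda H\Lambda$ and $E=0$. The operator $H$ commutes with $\Theta$ and is invertible, so (A1) holds.

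**The index.** The operator $H$ anticommutes with $\gamma_2\otimes1$. In this grading,
$$1-2P=\begin{pmatrix}0&q^*\\q&0\end{pmatrix},$$
where, in suitable bases, $q:\mathbb T^3\to SU(2)$ is the normalization of $\mu+i\sum_j\sin k_j\,\gamma_j$. The value $-1$ is regular and its only preimage is $k=0$. So $q$ has degree $\pm1$.

Let $\Pi=(1+\mathcal D)/2$. The odd index theorem [19] says that the index of $\Pi q\Pi$ on $\operatorname{ran}\Pi$ equals this degree up to sign.

The operators $P\Pi P$ and $\Pi P\Pi$ have the eigenvalue $\frac12$ with equal multiplicity. Taking kernels in $\operatorname{ran}\Pi$, we get
$$\nu(P)\equiv\dim\ker\Pi(1-2P)\Pi=\dim\ker\Pi q\Pi+\dim\ker\Pi q^*\Pi\equiv1\pmod 2 .$$
So (A2) holds.

**The surface states.** Now let $k=(k_1,k_2)$, $p=(\sin k_1,\sin k_2)$ and $b=2-\cos k_1-\cos k_2$. Then
$$\hat H(k)=p_1\Gamma_1+p_2\Gamma_2+h(k),\qquad\hat H(k)^2=|p|^2+h(k)^2 .$$
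In an eigenbasis of $i\Gamma_0\Gamma_3$, the operator $h(k)$ is two copies of
$$\begin{pmatrix}0&b-\mathsf S^*\\b-\mathsf S&0\end{pmatrix},$$
where $\mathsf S$ is the unilateral shift.

At the zeros of $p$ other than $k=0$ we have $b\ge2$. So $\hat H(k)$ is invertible for $k\neq0$.

Near $k=0$, the kernel of $h(k)$ is the span of $(b^j)_{j\ge0}$ tensored with a fixed eigenspace of $i\Gamma_0\Gamma_3$. On the orthogonal complement, $|h(k)|\ge1-b$. So there is a smooth isometry $\iota(k)$ from $\mathbb C^2$ onto this kernel with
$$\hat H(k)\iota(k)=\iota(k)\,p\cdot\gamma,\qquad p\cdot\gamma=p_1\gamma_1+p_2\gamma_2 .$$

**The conductivity.** On a fixed small neighbourhood of $k=0$,
$$2i\eta\hat G(k)=\iota(U_\eta-1)\iota^*+O(\eta),\qquad U_\eta=\frac{|p|^2-\eta^2+2i\eta\,p\cdot\gamma}{|p|^2+\eta^2}.$$
Outside this neighbourhood, $2i\eta\hat G(k)=O(\eta)$. Both errors are in operator norm and hold also for first derivatives in $k$. By Parseval's identity,
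$$4\sigma_R=\frac1{4\pi^2}\int_{\mathbb T^2}\sum_{j=1}^2\big\|\Lambda_R\,\partial_{k_j}(2i\eta\hat G(k))\big\|_2^2\,dk .$$

Take $R=R_\eta$. The errors contribute $O(\eta R^{1/2})\to0$ to the square root of this integral. The terms in which a derivative falls on $\iota$ or $\iota^*$ tend to zero by dominated convergence, because $U_\eta\to1$ for $k\ne0$.

The integrand of the remaining term is at most
$$\sum_{j=1}^2\|\partial_{p_j}U_\eta\|_2^2=\frac{16\eta^2}{(|p|^2+\eta^2)^2}.$$
The integral of this function over the neighbourhood tends to $16\pi$. Hence $\limsup_{\eta\downarrow0}\sigma_{R_\eta}\le1/\pi$, and part (a) gives the reverse inequality. ∎

This model also supplies disordered examples. Hypotheses (A1) and (A2) persist under any time-reversal invariant finite-range random bulk perturbation of norm uniformly smaller than the gap. The surface disorder may have any bounded strength.
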